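\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\pd}[1]{|#1|_{\rm par}}
\newcommand{\pb}[1]{\langle b,#1\rangle}

\begin{document}
\title[Scale-invariant divergence-free drifts]{On the Harnack inequality for scale-invariant divergence-free drifts}
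\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{eq}
\pa_tu+b\cdot\na u-\dv(a\na u)=0,\qquad \dv b=0,
\end{equation}
in subsets of $\R^n\times\R$, $n\ge2$. Throughout, $a=a(x,t)$ is a measurable symmetric matrix with $\nu\mathbb I\le a\le\nu^{-1}\mathbb I$, and the drift $b$ may be rough in both variables. We ask for which drifts the Harnack inequality holds uniformly at all scales, and how large its constant is.

The class of equations \eqref{eq} is preserved by the scaling
\begin{equation}\label{scaling}
u(x,t)\to u(\lambda x,\lambda^2t),\qquad b(x,t)\to\lambda b(\lambda x,\lambda^2t).
\end{equation}
Seregin, Silvestre, \v Sver\'ak and Zlato\v s \cite{SSSZ} gave evidence that one cannot go far beyond assumptions on $b$ which are invariant under \eqref{scaling}. Later work confirmed this. In supercritical Lebesgue spaces, local boundedness and a Harnack inequality at a single scale may persist \cite{AD}, but continuity is lost \cite{SVZ}. Our concern is the converse question: to what extent is scale invariance alone sufficient?

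Let $B(x,r)$ be the ball with center $x$ and radius $r$. For $z=(x,t)$ put $Q(z,r)=B(x,r)\times]t-r^2,t[$. We abbreviate $B(r)=B(0,r)$, $Q(r)=Q(0,r)$ and $Q=Q(1)$, and write $[d]_{x,r}(t)$ for the mean of $d(\cdot,t)$ over $B(x,r)$. The known sufficient conditions are mainly of two kinds.

\smallskip\noindent
(i) One can write $b=-\dv d$, that is, $b_j=-\pa_id_{ij}$, with a skew-symmetric \emph{stream matrix} $d$. Then \eqref{eq} takes the form
\begin{equation}\label{eqd}
\pa_tu-\dv((a+d)\na u)=0.
\end{equation}
Osada \cite{Os} treated bounded $d$. The main theorem of \cite{SSSZ} is the Harnack inequality, with the resulting Liouville theorem, for $d\in L_\infty(BMO)$ and solutions obeying a local energy inequality. In the same class, Friedlander and Vicol \cite{FV} proved H\"older continuity, and Qian and Xi \cite{QX} proved Gaussian bounds. Feng and Zhao \cite{FZ} recently obtained lower heat kernel bounds under a sector condition, which allows one to add a drift from $L_2(L_\infty)$.

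\smallskip\noindent
(ii) One can put $|b|$ in a scale-invariant Morrey space built on $L_\ell(L_q)$, where $\ell$ refers to time. Nazarov and Ural'tseva \cite{NU} proved the Harnack inequality when $1\le n/q+2/\ell<2$, even for $\dv b\le0$. For $q=\ell$ this requires $q>(n+2)/2$. The endpoint $q=1$ has been reached for time-independent drifts, see \cite{KV1,KV2}.

\smallskip
These parabolic conditions give, at each single scale, enough integrability to control the drift by the energy norm of the solution. We shall see that no such integrability is needed. Let $\Om$ be a bounded cylinder, and let $b$ be a divergence-free distribution of the form $b=-\dv D$, where the matrix $D\in L_1(\Om)$ need not be skew-symmetric. For a vector field $f$ set
\[
\pb f(t)=\int D_{ij}(x,t)\,\pa_if_j(x,t)\,dx .
\]
We say that $b\in\cM(\Om)$ if there is a $K$ such that
\begin{equation}\label{M}
\Big|\int\pb f\,dt\Big|\le K\,|Q(z,r)|\,\|\na f\|_\infty
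\quad\text{for all }Q(z,r)\subset\Om,\ f\in C_0^\infty(Q(z,r);\R^n).
\end{equation}
The least such $K$ is denoted by $\|b\|_{\cM(\Om)}$. Here and below, $\na$ acts in $x$ only. Each of the two conditions
\begin{align}
\sup_{Q(z,r)\subset\Om}\ \fint_{Q(z,r)}\big|d-[d]_{x,r}\big|&\le K,\label{osc}\\
\sup_{Q(z,r)\subset\Om}\ r\fint_{Q(z,r)}|b|&\le K\label{morrey}
\end{align}
immediately implies \eqref{M}. The first is the hypothesis of \cite{SSSZ} with the supremum in time replaced by the average in time. The second is the Morrey condition with $q=\ell=1$, the weakest one in its scale.

More generally, let $\mathcal B$ be any normed space of divergence-free drifts on $\R^{n+1}$ whose norm is invariant under translations and under \eqref{scaling}. Suppose only that, in the one cylinder $Q$, each $b\in\mathcal B$ can be written as $-\dv D$ with $\fint_Q|D|\le c\|b\|_{\mathcal B}$. Rescaling then gives \eqref{M} with $K=c\|b\|_{\mathcal B}$. Thus $\cM$ is the largest scale-invariant space of drifts which embeds locally into $L_1(W^{-1}_1)$. Our main result covers all of it. Weak solutions are introduced in Definition \ref{def}.

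\begin{theorem}\label{T1}
There is a constant $C=C(n,\nu)$ with the following property. Let $\|b\|_{\cM(Q)}\le K$, and let $u$ be a nonnegative weak solution to \eqref{eq} in $Q$. If $Q(z,R)\subset Q$ and $z_R=(x,t-R^2/2)$, then
\begin{equation}\label{harnack}
\sup_{Q(z_R,R/2)}u\le e^{C(1+K)^3}\inf_{Q(z,R/2)}u .
\end{equation}
If, in addition, $b$ has a stream matrix with $\fint_{Q(z,R)}|d-[d]_{x,R}|^2\le\Gamma^2$, then \eqref{harnack} also holds with the constant $e^{C(1+K+\Gamma)^2}$.
\end{theorem}

\begin{theorem}\label{T2}
(i) If $\|b\|_{\cM(Q)}\le K$, then every weak solution to \eqref{eq} in $Q$ is locally H\"older continuous, with parabolic exponent $e^{-C(1+K)^3}$.

(ii) There is $c_*=c_*(n,\nu)>0$ such that, if
\[
\|b\|_{\cM(Q(R))}\le c_*(\ln\ln R)^{1/3}\qquad\text{for all large }R,
\]
then every bounded weak solution to \eqref{eq} in $\R^n\times]-\infty,0[$ is constant.
\end{theorem}

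{\it Remark.} If $d\in L_{s,\rm loc}$ for some $s>2$, every distributional solution to \eqref{eqd} with $u,\na u\in L_{2,\rm loc}$ is a weak solution in our sense (Lemma \ref{L.class}). So these theorems contain the Harnack inequality and the Liouville theorem of \cite{SSSZ}, without the local energy inequality as a hypothesis. For that class the Harnack constant is at most $\exp(C(1+\|d\|^2_{L_\infty(BMO)}))$. For time-independent $d$, condition \eqref{osc} is the $BMO$ condition, so the enlargement of the class is a parabolic phenomenon. At the end of Section \ref{S3} we exhibit drifts in $\cM$ which lie outside the sum of the spaces in (i) and (ii).
\medskip

The growth rate in Theorem \ref{T2}(ii) is not claimed to be optimal; the counterexample in \cite{SSSZ} has growth $\ln R\,\ln\ln R$. Theorem \ref{T1}, on the other hand, is sharp in three respects. In particular, the cube in \eqref{harnack} cannot be replaced by the square familiar from bounded stream matrices. For a positive function $u$ on $Q$, let $\mathcal H(u)$ be the ratio of the supremum to the infimum in \eqref{harnack} for $z=0$ and $R=1$.

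\begin{theorem}\label{T3}
Let $a=\mathbb I$. There is $c=c(n)>0$ such that the following hold.

(i) For each large $K$ there are a smooth stream matrix satisfying \eqref{osc} and a positive classical solution to \eqref{eq} in $Q$ with $\mathcal H(u)\ge e^{cK^3}$.

(ii) For each $K>0$ there are a smooth stream matrix with $|d|\le K$ in $Q$ and a positive classical solution with $\mathcal H(u)\ge e^{cK^2}$.

(iii) If $0<s<1$, then $\mathcal H(u)$ cannot be bounded in terms of
\[
\sup_{Q(z,r)\subset Q}\fint_{Q(z,r)}|d-[d]_{x,r}|^s,
\]
even for bounded drifts and positive Lipschitz solutions.
\end{theorem}

The difficulty in Theorem \ref{T1} is that \eqref{osc} does not improve itself in the way the $BMO$ condition does. The drift may have no time integrability above $L_1$, and then the term $d\na u$ has no meaning for a general $u$ of finite energy. We use instead the regularity of solutions in time, measured by a Haj\l asz gradient \cite{Ha} for the parabolic metric. This gradient controls the drift term. Through the equation, the drift term in turn controls this gradient. The two estimates close on time intervals which are shorter than the diffusive ones by a factor of order $K^{-2}$.

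Theorems \ref{T1} and \ref{T2} are proved in Section \ref{S2}, and Theorem \ref{T3} in Section \ref{S3}. Several tools are borrowed. The bound on the drift term rests on Lipschitz truncation \cite{AF,KL}, which was applied to elliptic equations with unbounded stream matrices in \cite{Su}. It is a parabolic relative of the duality between the Hardy space and $BMO$; see \cite{KS} for the link between Haj\l asz gradients and Hardy spaces. The final steps follow Moser \cite{M1,M2} and Bombieri and Giusti \cite{BG}, including their use of small powers of $u$ to obtain sharp constants. For recent sharp constants in the symmetric, degenerate elliptic case, see \cite{AAKT}.

\section{Regularity of weak solutions}\label{S2}

We use the metric $\pd{z-z'}=\max\{|x_1-x_1'|,\dots,|x_n-x_n'|,|t-t'|^{1/2}\}$. In this section, ``Lipschitz'' for functions of $z$ refers to this metric. A function $g\ge0$ is an \emph{H-gradient} (Haj\l asz gradient) of $w$ on a set $E$ if
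\[
|w(z)-w(z')|\le\pd{z-z'}\,(g(z)+g(z'))
\]
for all $z,z'\in E$ outside a null set. Let $X_p(\Om)$ consist of those $w\in L_{p,\rm loc}(\Om)$ which have an H-gradient in $L_p$ near each point, or equivalently on each compact subset. By $w_\eps$ we denote the convolution of $w$ with $\eps^{-n-2}\varrho(x/\eps,t/\eps^2)$, where $\varrho\ge0$ is an even mollifier supported in $\{\pd z<1\}$.

Let $b\in\cM(\Om)$ and $w\in X_1(\Om)$. Proposition \ref{P.dual} below shows that
\[
\pb{w\xi}=\lim_{\eps\to0}\pb{(w\xi)_\eps}
\]
exists in $L_1(dt)$ for each $\xi\in C_0^\infty(\Om;\R^n)$. This defines the product $bw$ as the distribution $\xi\mapsto\int\pb{w\xi}dt$.

\begin{definition}\label{def}
A function $u$ is a \emph{weak solution} to \eqref{eq} in $\Om$ if $u\in X_p(\Om)$ for some $p>1$, $\na u\in L_{2,\rm loc}(\Om)$, and
\begin{equation}\label{weak}
\int u\,\pa_t\varphi\,dz+\int\pb{u\na\varphi}\,dt=\int a\na u\cdot\na\varphi\,dz\qquad\forall\varphi\in C_0^\infty(\Om).
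\end{equation}
A weak solution in $\R^n\times]-\infty,0[$ is a weak solution in every $Q(R)$.
\end{definition}

The plan is as follows. We first estimate the drift term and show that a change of the time unit makes the drift small, at the price of a small diffusion. A Poincar\'e inequality for solutions does not see the smallness of the diffusion. It gives $u\in X_2$ and then a chain rule. After that, Moser's method can be applied directly to weak solutions.

Unless stated otherwise, $c$ denotes positive constants depending only on $n$ and $\nu$. Suprema and infima are essential ones.

\subsection{Local set-up and the drift term}

A \emph{box} of side $r$ is a set $P=\cC\times I$, where $\cC$ is an open cube of side $r$ with edges parallel to the axes and $I$ is an open interval of length $r^2$. Write $(w)_P=\fint_Pw$. For $z\in P$ define
\[
Mw(z)=\sup_{P'}\fint_{P'}|w|,\qquad Nw(z)=\sup_{P'}\frac1{r'}\fint_{P'}|w-(w)_{P'}|,
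\]
where $P'$ runs over the boxes with $z\in P'\subset P$, and $r'$ is the side of $P'$. The operator $M$ is of weak type $(1,1)$. For $p>1$, its norm in $L_p(P)$ is a finite number $\|M\|_p$, which is independent of $P$ and nonincreasing in $p$. We need four standard facts.

\smallskip\noindent
(H1) If $g$ is an H-gradient of $w$ on $P$, then $Nw\le2Mg$. Conversely, $cNw$ is an H-gradient of $w$ on $P$, and $|w-(w)_P|\le crNw$ a.e. The converse follows by telescoping means over boxes which shrink to a Lebesgue point, since any $z,z'\in P$ lie in a box $P'\subset P$ of side at most $2\pd{z-z'}$.

\smallskip\noindent
(H2) If $1<p<n+2$ and $1/p^*=1/p-1/(n+2)$, then
\[
\|w\|_{p^*,P}\le c(n,p)\big(\|Nw\|_{p,P}+r^{-1}\|w\|_{p,P}\big).
\]
This is Haj\l asz's Sobolev inequality \cite[Theorem 6]{Ha} on the metric space $P$.

\smallskip\noindent
(H3) If $|f(z)-f(z')|\le\pd{z-z'}(h(z)+h(z'))(g(z)+g(z'))$ on $P$, then averaging gives $Nf\le2M(hg)+2Mh\,Mg$. When $1/p+1/q<1$, the $L_1(P)$ norm of the right side is at most $c(n,p,q,r)\|h\|_{q,P}\|g\|_{p,P}$.

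\smallskip\noindent
(H4) Let $g$ be an H-gradient of $w$ on $P$. Let $\xi$ be Lipschitz on $\R^n\times I$ and vanish for $x$ outside a compact set $\cC'\subset\cC$. Then $(\|\xi\|_\infty g+\Lip(\xi)|w|)1_{\cC'}(x)$ is an H-gradient of $w\xi$ on $\R^n\times I$.

\smallskip
In the rest of this subsection, $\|b\|_{\cM(\Om)}\le K$.

\begin{lemma}\label{L.grid}
Let $f$ and $\na f$ be bounded on $\R^n\times I$, and let $0<\rho^2\le|I|$. Let $U$ be the union of the cylinders $Q(z,\rho)\subset\R^n\times I$ which meet $\{f\ne0\}$. If $U\subset\Om$, then
\[
\int_I|\pb f|\,dt\le cK\big(\|\na f\|_\infty+\rho^{-1}\|f\|_\infty\big)|U|.
\]
\end{lemma}

\begin{proof}
Since $D\in L_1$, mollification extends \eqref{M} to measurable fields on $Q(z,r)$ which have a bounded spatial gradient and vanish near the lateral boundary. We may then multiply the field by the sign of $\pb f(t)$, so the absolute value in \eqref{M} can be moved inside the integral.

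Take a partition of unity $\zeta_i\in C_0^\infty(B(x_i,\rho))$ on $\R^n$, with $|\na\zeta_i|\le c/\rho$ and bounded overlap of the balls. Cover $I$, up to finitely many points, by intervals $I_l\subset I$ of length $\rho^2$ with overlap at most two. Apply \eqref{M} to $\zeta_if$ in each cylinder $B(x_i,\rho)\times I_l$ which meets $\{f\neq0\}$, and add the results.
\end{proof}

The first consequence concerns the change of the time unit. For $0<\theta\le2^{-8}$ put
\begin{equation}\label{slow}
T=1/\theta,\qquad\Om_\theta=B(7/8)\times]-T,0[,\qquad b^\theta(x,t)=\theta b(x,\theta t).
\end{equation}

\begin{lemma}\label{L.slow}
If $\Om=Q$, then $\|b^\theta\|_{\cM(\Om_\theta)}\le cK\sqrt\theta$.
\end{lemma}

\begin{proof}
Let $f\in C_0^\infty(Q(z,r))$ with $Q(z,r)\subset\Om_\theta$. The field $\tilde f(y,s)=f(y,s/\theta)$ is supported in $B(x,r)\times I$ with $|I|=\theta r^2$, and $\int\langle b^\theta,f\rangle dt=\int\pb{\tilde f}dt$. Use Lemma \ref{L.grid} with $\rho=\sqrt\theta\,r$. We have $U\subset B(x,r+2\rho)\times I\subset Q$ and $\|f\|_\infty\le r\|\na f\|_\infty$. So the integral is bounded by $cK\theta^{-1/2}\|\na f\|_\infty\,\theta r^{n+2}$.
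\end{proof}

The second consequence is that the cylinder in \eqref{M} can be replaced by an arbitrary open set, provided that the field is also regular in time.

\begin{lemma}\label{L.lip}
Let $P=\cC\times I\subset\Om$ be a box. If $h$ is $\lambda$-Lipschitz on $\R^n\times I$ and vanishes for $x\notin\cC$, then
\[
\int_I|\pb h|\,dt\le cK\lambda\,|\{h\ne0\}|.
\]
\end{lemma}

\begin{proof}
Choose $\zeta\in C_0^\infty(]1/2,2[)$ with $\sum_{k\in\mathbb Z}\zeta(2^{-k}s)=1$ for $s>0$, and put $h_k=\zeta(2^{-k}|h|)h$. Then $|h_k|\le c2^k$ and $|\na h_k|\le c\lambda$. Let $r$ be the side of $P$ and $\rho=2^{k-3}/\lambda$. Since $|h|\le\lambda r$, we have $\rho\le r$ unless $h_k\equiv0$.

On a cylinder of radius $\rho$, the field $h$ varies by at most $2^{k-2}$. Hence the set $U$ which Lemma \ref{L.grid} associates with $h_k$ lies in $\{2^{k-2}<|h|<2^{k+2}\}\subset P$, and
\[
\int_I|\pb{h_k}|\,dt\le cK\lambda\,|\{2^{k-2}<|h|<2^{k+2}\}|.
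\]
These sets have bounded overlap. Moreover, $\na h=\sum_k\na h_k$ a.e., with uniformly bounded partial sums. Summation in $k$ finishes the proof.
\end{proof}

\begin{proposition}\label{P.dual}
Let $P=\cC\times I\subset\Om$ be a box and let $\cC'\subset\cC$ be compact. Let $f$ be a vector field with an H-gradient $g\in L_1$ on $\R^n\times I$, where $f$ and $g$ vanish for $x\notin\cC'$.

(a) The limit $\pb f=\lim\pb{f_\eps}$ exists in $L_{1,\rm loc}(I)$. It agrees with the original pairing when $f$ is Lipschitz, and
\begin{equation}\label{dual}
\int_I|\pb f|\,dt\le cK\int_Pg\,dz.
\end{equation}

(b) For each $\lambda>0$ there is a $c\lambda$-Lipschitz field $f^\lambda$, independent of $b$ and vanishing for $x\notin\cC'$, such that
\[
\int_I|\pb{f-f^\lambda}|\,dt\le cK\int_{\{g>\lambda\}}g\,dz.
\]

(c) Let $(f_k,g_k)$ be a sequence of such pairs. If $f_k\to0$ in measure and the $g_k$ are uniformly integrable, then $\pb{f_k}\to0$ in $L_1(I)$.
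\end{proposition}

\begin{proof}
Comparison with points outside $\cC'\times I$ shows that $f\in L_1$. After removal of a null set, $f$ is $2\lambda$-Lipschitz on $\{g\le\lambda\}$. Let $f^\lambda$ be its McShane extension, taken componentwise. The field $f-f^\lambda$ vanishes a.e.\ on $\{g\le\lambda\}$, and it has the H-gradient $cg1_{\{g>\lambda\}}$.

Suppose first that $f$ is Lipschitz. We write
\[
f=f^{2^{-m}}+\sum_{k=-m}^{m-1}\big(f^{2^{k+1}}-f^{2^k}\big)+\big(f-f^{2^m}\big)
\]
and apply Lemma \ref{L.lip} to each term. This bounds $\int_I|\pb f|dt$ by
\[
cK\Big(2^{-m}|P|+\sum_{k\in\mathbb Z}2^k|\{g>2^k\}|+(\Lip(f)+2^m)|\{g>2^m\}|\Big).
\]
Letting $m\to\infty$ gives \eqref{dual}.

For general $f$, we work in slightly smaller boxes concentric with $P$, with time interval $I'\Subset I$. A mollified H-gradient is an H-gradient of the mollified field. So for small $\eps$ the case already treated gives
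\[
\int_{I'}|\pb{f_\eps}|\,dt\le cK\int g\,dz,\qquad
\int_{I'}|\pb{(f-f^\lambda)_\eps}|\,dt\le cK\int_{\{g>\lambda\}}g\,dz.
\]
For any Lipschitz field $h$, in particular for $h=f^\lambda$, we have $\na h_\eps\to\na h$ boundedly and a.e. Hence $\pb{h_\eps}\to\pb h$ in $L_1(I')$. As $\lambda$ is arbitrary, $\pb{f_\eps}$ is Cauchy in $L_1(I')$, and (a) and (b) follow.

To prove (c), fix $\lambda$ and choose $\tau_k\to0$ with $|\{|f_k|>\tau_k\}|\to0$. Let $h_k$ be the composition of $f_k^\lambda$ with the projection of $\R^n$ onto the closed ball of radius $\tau_k$. Then $h_k\to0$ uniformly and $|\na h_k|\le c\lambda$. So $\na h_k(\cdot,t)\to0$ weak-star for each $t$, and $\pb{h_k}\to0$ in $L_1(I)$ by dominated convergence. The field $f_k^\lambda-h_k$ is $c\lambda$-Lipschitz and vanishes a.e.\ outside $\{g_k>\lambda\}\cup\{|f_k|>\tau_k\}$. By Lemma \ref{L.lip} and (b),
\[
\limsup_{k\to\infty}\int_I|\pb{f_k}|\,dt\le cK\sup_k\int_{\{g_k>\lambda\}}g_k\,dz,
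\]
and the right side tends to zero as $\lambda\to\infty$.
\end{proof}

Together with (H4) and a partition of unity, this justifies the definition of $bw$. By (c), the pairing does not depend on the way in which $f$ is mollified. Therefore it commutes with multiplication by smooth functions of $t$, with translations, and with the changes of variables \eqref{scaling} and \eqref{slow}. Note also that $\pb{\na\varphi}=0$ for smooth $\varphi$ with compact support in $x$, because $\dv b=0$.

\subsection{Higher integrability and the chain rule}

The next lemma is the usual Poincar\'e inequality for solutions of parabolic equations (compare \cite{GS}), with the drift estimated by Proposition \ref{P.dual}. It matters that the same box appears on both sides.

\begin{lemma}\label{L.poinc}
Let $\|b\|_{\cM(\Om)}\le\delta$ and let $P\Subset\Om$ be a box of side $r$. Suppose that $w\in X_1(\Om)$ has the H-gradient $g$ on $P$, and that
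\[
\pa_tw+\dv(bw)=\dv F+S\quad\text{in }P,\qquad \na w,F,S\in L_1(P).
\]
Then
\begin{equation}\label{poinc}
\frac1r\fint_P|w-(w)_P|\le c\fint_P\big(|\na w|+|F|+r|S|+\delta g\big).
\end{equation}
If $b=0$, the last term can be omitted and $w\in L_1(P)$ suffices.
\end{lemma}

\begin{proof}
Take $\varphi\in C_0^\infty(\cC)$ with $\int\varphi=1$ and $|\na^k\varphi|\le cr^{-n-k}$ for $k\le2$. Put $m(t)=\int w\varphi\,dx$. The Poincar\'e inequality in $x$ gives $\fint_P|w-m|\le cr\fint_P|\na w|$. By the equation,
\[
m'=\pb{(w-(w)_P)\na\varphi}-\int F\cdot\na\varphi\,dx+\int S\varphi\,dx.
\]
Since $\int_P|w-(w)_P|\le2r\int_Pg$, it follows from (H4) and \eqref{dual} that
\[
\int_I|m'|\,dt\le cr^{-n-1}\int_P(\delta g+|F|+r|S|)\,dz.
\]
The two estimates imply \eqref{poinc}.
\end{proof}

We shall apply \eqref{poinc} with $g=cNw$ to all boxes $P'\subset P$. The result will be a pointwise inequality
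\begin{equation}\label{self}
Nw\le h+c_0\delta M(Nw)\quad\text{in }P,
\end{equation}
with some function $h$ and a constant $c_0=c_0(n)$. Suppose that $Nw\in L_p(P)$ and $c_0\delta\|M\|_p\le1/2$ for some $p>1$. Then $(c_0\delta)^kM^k(Nw)\to0$ in $L_p(P)$. Iterating \eqref{self}, as in Rubio de Francia's algorithm, we get
\begin{equation}\label{absorb}
Nw\le\cR h:=\sum_{k\ge0}(c_0\delta)^kM^kh .
\end{equation}
The operator $\cR$ is sublinear, and its norm in $L_s(P)$ is at most $2$ for every $s\ge p$.

\begin{lemma}\label{L.class}
Let $b\in\cM(\Om)$.

(i) Every weak solution belongs to $X_2(\Om)$.

(ii) Let $u,\na u\in L_{2,\rm loc}$. Suppose that $u$ solves \eqref{eqd} in distributions, with $d\in L_{s,\rm loc}$ for some $s>2$. Alternatively, suppose that $u$ solves \eqref{eq} in distributions, with $b\in L_{2,\rm loc}$ and $u$ locally in $L_\infty(L_2)$. In either case, $u$ is a weak solution.
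\end{lemma}

\begin{proof}
(i) Let $u\in X_p$ with $1<p\le2$. The claim is local, so after scaling we may take $\Om=Q$ and consider only $|x|<7/8$. By Lemma \ref{L.slow}, we can choose $\theta$ so that $\delta=\|b^\theta\|_{\cM(\Om_\theta)}$ satisfies $c_0\delta\|M\|_p\le1/2$. Apply Lemma \ref{L.poinc} to $w(x,t)=u(x,\theta t)$, with $|F|\le c|\na w|$ and $S=0$. On any box $P\Subset\Om_\theta$ we obtain \eqref{self} with $h=cM|\na w|$. Hence
\begin{equation}\label{X2}
\|Nw\|_{2,P}\le c\|\na w\|_{2,P}.
\end{equation}
The change of time is bi-Lipschitz, so $u\in X_2$.

(ii) We have $\pa_tu=\dv F$, with $F=(a+d)\na u$ in the first case and $F=a\na u-bu$ in the second. In the second case $u\in L_{2(n+2)/n,\rm loc}$ by the standard parabolic embedding. So in both cases $F\in L_{p,\rm loc}$ for some $p\in]1,2]$. Lemma \ref{L.poinc} without drift gives $Nu\le cM(|\na u|+|F|)$, and thus $u\in X_p$. Finally, $(u\na\varphi)_\eps\to u\na\varphi$ in $L_2$ together with the spatial gradients. Therefore $\pb{u\na\varphi}$ equals $-\int d\na u\cdot\na\varphi\,dx$ in the first case and $\int ub\cdot\na\varphi\,dx$ in the second.
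\end{proof}

We now show that weak solutions are renormalized. The proof is a commutator argument in the spirit of \cite{DL}.

\begin{proposition}\label{P.chain}
Let $b\in\cM(\Om)$ and let $u$ be a weak solution. If $\beta\in C^\infty(\R)$ and $\beta''$ is bounded, then $\beta(u)\in X_1(\Om)$ and
\begin{equation}\label{chain}
\pa_t\beta(u)+\dv(b\beta(u))=\dv(a\na\beta(u))-\beta''(u)\,a\na u\cdot\na u.
\end{equation}
\end{proposition}

\begin{proof}
It suffices to test \eqref{chain} with $\varphi\in C_0^\infty(P)$, where $P\Subset\Om$ is a box. In this proof, constants may depend on $\beta$ and $\varphi$, and $M$ is taken over all boxes in $\R^{n+1}$. Multiply $u$ by a cut-off function equal to one near $\overline P$. By Lemma \ref{L.class} and (H2), we may then assume that $u\in L_{2(n+2)/n}(\R^{n+1})$ and that $u$ has an H-gradient $g\in L_2(\R^{n+1})$.

Put $\Phi=\beta'(u_\eps)\varphi$ and use $\Phi_\eps$ as the test function in \eqref{weak}. We have
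\[
\int u\,\pa_t\Phi_\eps\,dz=\int\beta(u_\eps)\pa_t\varphi\,dz\to\int\beta(u)\pa_t\varphi\,dz,
\]
and $\na\Phi_\eps\to\na(\beta'(u)\varphi)$ in $L_2$. For the drift term we use the identity
\begin{equation}\label{comm}
u\na\Phi_\eps=(u-u_\eps)\na\Phi_\eps+(\Phi-\Phi_\eps)\na u_\eps+\beta(u_\eps)\na\varphi+\na\big(u_\eps\Phi_\eps-\beta(u_\eps)\varphi\big).
\end{equation}
The last term pairs with $b$ to zero.

The function $g_0=c(Mg+Mu+1_P)\in L_2$ is an H-gradient of both $u$ and $\Phi$, for all $\eps$. Put $G=cMg_0\in L_2$ with $c$ large, and let $w$ be either $u$ or $\Phi$. For a.e.\ $z$, the mean of $|w-w(z)|$ over the parabolic $2\eps$-neighborhood of $z$ is at most $c\eps Mg_0(z)$. Therefore
\begin{gather*}
|w-w_\eps|\le\eps G,\qquad|\na w_\eps|\le G,\\
|\na w_\eps(z)-\na w_\eps(z')|\le\eps^{-1}\pd{z-z'}\,G(z)\quad\text{if }\pd{z-z'}\le\eps .
\end{gather*}
Also, $G$ is an H-gradient of $w$ and of $w_\eps$. It follows that the first two terms on the right of \eqref{comm} are bounded by $\eps G^2$ and have the H-gradient $cG^2$. To check the latter, use the product rule when $\pd{z-z'}\le\eps$, and the bound $\eps G^2$ otherwise. For small $\eps$ these terms are supported in a fixed compact subset of $P$. By (H4) and Proposition \ref{P.dual}(c), their pairings with $b$ tend to zero.

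Finally, $\beta(u_\eps)$ and $\beta(u)$ satisfy the hypothesis of (H3) with $h=c(1+Mu)\in L_{2(n+2)/n}(P)$ and with $G$ in place of $g$. So they have a common H-gradient in $L_1(P)$, and they are bounded by $ch^2$. Using (H4) and Proposition \ref{P.dual}(c) again, we get $\pb{\beta(u_\eps)\na\varphi}\to\pb{\beta(u)\na\varphi}$ in $L_1(dt)$. This proves \eqref{chain}.
\end{proof}

\subsection{Moser iteration}

We fix the exponents
\[
\frac1p=\frac12+\frac1{4n+8},\qquad\frac1q=\frac12-\frac2{4n+8},\qquad p_1=1+\frac1{2n+2}.
\]
Then $p_1<p<2<q$, $1/p+1/q<1$ and $\chi:=p^*/q>1$. Let $\delta=\delta(n,\nu)\in]0,1]$ satisfy $c_0\delta\|M\|_{p_1}\le1/2$. One more smallness condition on $\delta$ will appear in Lemma \ref{L.log}.

Let $u$ be a weak solution in $Q$, with $\|b\|_{\cM(Q)}\le K$. By Lemma \ref{L.slow} there is a $\theta\le2^{-8}$ such that
\begin{equation}\label{theta}
\|b^\theta\|_{\cM(\Om_\theta)}\le\delta,\qquad T=1/\theta\le c(1+K)^2.
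\end{equation}
Until the end of the proof of Theorem \ref{T1} we use the new time variable, and write $u$, $a$, $b$ for $u(x,\theta t)$, $a(x,\theta t)$, $b^\theta$. Identity \eqref{chain} becomes
\begin{equation}\label{chain2}
\pa_t\beta(u)+\dv(b\beta(u))=\theta\dv(a\na\beta(u))-\theta\beta''(u)\,a\na u\cdot\na u\quad\text{in }\Om_\theta .
\end{equation}
The constants $c$ do not depend on $\theta$.

Let $P\Subset\Om_\theta$ be a box of side $1/(8\sqrt n)$. For $1/2\le r\le1$, consider the boxes with the same spatial center as $P$ whose side is $r$ times that of $P$. Among these, let $P_r^+$ be the one concentric with $P$, and let $P_r^-$ be the one with the same final time as $P$.

\begin{lemma}\label{L.rev}
Let $\gamma$ be smooth and positive, with bounded derivative, on a closed half-line or line containing the range of $u$. Suppose that $\beta=\gamma^2$ is convex or concave and that, for some $\kappa>0$,
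\begin{equation}\label{kappa}
\kappa\,\gamma'^2\le\theta|\beta''|\le3\kappa\,\gamma'^2.
\end{equation}
Then $w=\gamma(u)$ satisfies
\begin{equation}\label{rev}
\|w\|_{\chi q,P_\rho}\le c\,(1+\kappa^{-1})(r-\rho)^{-2}\|w\|_{q,P_r},\qquad 1/2\le\rho<r\le1,
\end{equation}
for the family $P_r=P_r^+$. If $\beta$ is convex, the same holds for the family $P_r=P_r^-$.
\end{lemma}

\begin{proof}
Put $E=(1+\kappa)|\na w|^2$ and $Y(r)=\int_{P_r}E\,dz$. Note that $w\in X_2$ and $Y(1)<\infty$. We first show that
\begin{equation}\label{Nw}
\|Nw\|_{p,P_r}\le cY(r)^{1/2},
\end{equation}
where $N$ is taken relative to $P_r$. For $\tau>0$ let $\gamma_\tau=(\gamma^2+\tau^2)^{1/2}$. Then
\[
|\gamma_\tau-\gamma|\le\tau,\qquad|\gamma_\tau'|\le|\gamma'|,\qquad
\theta|\gamma_\tau''|=\theta\Big|\frac{\beta''}{2\gamma_\tau}-\frac{\gamma^2\gamma'^2}{\gamma_\tau^3}\Big|\le\frac{2(1+\kappa)\gamma'^2}\tau .
\]
Moreover, $cNw$ is an H-gradient of $\gamma_\tau(u)$. By \eqref{chain2}, Lemma \ref{L.poinc} applies to $\gamma_\tau(u)$ with $|F|\le c|\na w|$ and $|S|\le cE/\tau$. For a box $P'\subset P_r$ of side $r'$ it gives
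\[
\frac1{r'}\fint_{P'}|w-(w)_{P'}|\le\frac{2\tau}{r'}+c\Big(\fint_{P'}E\Big)^{1/2}+\frac{cr'}\tau\fint_{P'}E+c_0\delta\fint_{P'}Nw .
\]
Optimizing in $\tau$ separately for each $P'$, we obtain \eqref{self} with $h=c(ME)^{1/2}$. Since $p<2$, the weak $(1,1)$ bound for $M$ yields $\|h\|_{p,P_r}\le cY(r)^{1/2}$. Now \eqref{Nw} follows from \eqref{absorb}.

Let $\psi\ge0$ be a smooth function equal to one on $P_\rho$, whose derivatives of order at most two are bounded by $c(r-\rho)^{-2}$. For the family $P_r^+$ we take $\psi$ compactly supported in $P_r$. For the family $P_r^-$ we only require that it vanish near the parabolic boundary of $P_r$. By \eqref{chain2},
\begin{multline*}
\frac d{dt}\int w^2\psi\,dx+\theta\int\psi\beta''(u)\,a\na u\cdot\na u\,dx\\
=\int w^2\pa_t\psi\,dx-2\theta\int w\,a\na w\cdot\na\psi\,dx+\pb{w^2\na\psi}.
\end{multline*}
By \eqref{dual}, (H3), (H4) and \eqref{Nw},
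\begin{align*}
\int|\pb{w^2\na\psi}|\,dt&\le\frac c{(r-\rho)^2}\int_{P_r}\big(N(w^2)+w^2\big)dz\\
&\le\frac c{(r-\rho)^2}\Big(\|w\|_{q,P_r}Y(r)^{1/2}+\|w\|_{q,P_r}^2\Big).
\end{align*}
The other two terms on the right obey the same bound. We integrate in time. The boundary term vanishes for $P^+_r$, and it has the favorable sign for $P^-_r$ when $\beta$ is convex. Using \eqref{kappa} and Young's inequality, we find
\[
Y(\rho)\le\tfrac12Y(r)+c(1+\kappa^{-1})^2(r-\rho)^{-4}\|w\|^2_{q,P_r}.
\]
The standard iteration over radii \cite[Lemma 1.1]{GG} removes the term $\frac12Y(r)$, and so
\begin{equation}\label{cacc}
Y(\rho)\le c(1+\kappa^{-1})^2(r-\rho)^{-4}\|w\|^2_{q,P_r}.
\end{equation}
It remains to combine this with (H2) and \eqref{Nw} on $P_\rho$.
\end{proof}

\begin{lemma}\label{L.sup}
Weak solutions are locally bounded. If $\inf u>0$, then for $0<\alpha\le\theta$ and $1/2\le\rho<r\le1$,
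\begin{equation}\label{sup}
\sup_{P^\pm_\rho}u^{\pm\alpha}\le c(r-\rho)^{-c}\int_{P^\pm_r}u^{\pm\alpha}\,dz .
\end{equation}
\end{lemma}

\begin{proof}
Assume that $\inf u>0$. We claim that, for $m\ne0$ with $|m-1|\ge1-\chi^{-1/2}$,
\begin{equation}\label{step}
\|u^{m/2}\|_{\chi q,P^\pm_\rho}\le c\,(1+|m|/\theta)(r-\rho)^{-2}\|u^{m/2}\|_{q,P^\pm_r},
\end{equation}
where $\pm$ is the sign of $m$. For $m<2$, use Lemma \ref{L.rev} with $\gamma(s)=s^{m/2}$ and $\kappa=4\theta|m-1|/|m|$. For $m\ge2$, use
\[
\gamma_L(s)=\frac m2\int_0^s\Big(\frac{Ly}{L+y}\Big)^{m/2-1}dy .
\]
This function is convex and Lipschitz. The quotient $\gamma_L''/\gamma_L'$ is nonincreasing, so $\gamma_L\gamma_L''/\gamma_L'\le\int_0^s\gamma_L''\le\gamma_L'$. Hence \eqref{kappa} holds with $\kappa=2\theta$. As $L\to\infty$ we have $\gamma_L(s)\uparrow s^{m/2}$, and \eqref{step} follows.

Choose an integer $k$ such that $\alpha_0=\frac q2\chi^{-k-1/2}$ lies in $]\alpha/\chi,\alpha]$. The numbers $m_j=\pm\chi^{j-k-1/2}$, $j\ge0$, are admissible in \eqref{step}, and $|m_j|/\theta\le\chi^j$. Put $r_j=\rho+2^{-j}(r-\rho)$ and
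\[
A_j=\Big(\int_{P^\pm_{r_j}}u^{\pm\alpha_0\chi^j}dz\Big)^{\chi^{-j}}.
\]
Then $A_{j+1}\le\big(c(4\chi)^j(r-\rho)^{-2}\big)^{q\chi^{-j}}A_j$. Iteration gives \eqref{sup} with $\alpha_0$ in place of $\alpha$. Raise that inequality to the power $\alpha/\alpha_0\in[1,\chi[$ and apply H\"older's inequality to obtain \eqref{sup}.

For a solution of arbitrary sign, let $\ell(s)=\ln(1+e^s)$. We have $0\le\ell\ell''\le\ell'^2$ and $\gamma_L(s)\le s\gamma_L'(s)$. Thus $\gamma=\gamma_L\circ\ell$ satisfies $0\le\gamma\gamma''\le2\gamma'^2$, and \eqref{kappa} again holds with $\kappa=2\theta$. So \eqref{step} is valid for $\ell(u)$ and all $m\ge2$. Since $u\in X_2\subset L_{q,\rm loc}$, iteration from $m=2$ shows that $u$ is bounded above on $P^+_{1/2}$. The same applies to $-u$. By translation and scaling, $u$ is bounded near every point.
\end{proof}

\subsection{Estimates of $\ln u$}

In this subsection $\inf u>0$ and $v=\ln u$. Let $\omega(x)$ be the multiple of $(9/16-|x|^2)_+^2$ with integral one, and put
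\[
V(t)=\int v(x,t)\,\omega(x)\,dx .
\]
To treat both parts of Theorem \ref{T1} at once, we set
\[
\Lambda=1+KT\quad\text{for the first part},\qquad\Lambda=1+\Gamma^2\quad\text{for the second part},
\]
where $\Gamma$ refers to the cylinder $Q$ in the original variables.

If we used only \eqref{theta} and chained $T$ unit time intervals, the exponent in \eqref{harnack} would be $4$. To gain one power, we also use \eqref{M} in the original cylinder $Q$. In the present variables it says that
\begin{equation}\label{top}
\int_{-T}^0|\pb h|\,dt\le cK\|\na h\|_\infty\qquad\text{if $h=0$ for $|x|\ge3/4$.}
\end{equation}
The right side does not contain the length $T$ of the time interval.

\begin{lemma}\label{L.log}
Let $\delta$ be small enough, depending on $n$ and $\nu$. For $t_1,t_2\in]-T,0[$ outside a null set and with $t_2-t_1\ge1$, we have
\begin{equation}\label{log}
V(t_2)-V(t_1)\ge\frac{\nu\theta}2\int_{t_1}^{t_2}\!\!\int|\na v|^2\omega\,dx\,dt-c_1\Lambda,\qquad c_1=c_1(n,\nu).
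\end{equation}
\end{lemma}

\begin{proof}
Put $J=]t_1,t_2[$ and $W=\theta\int_J\int|\na v|^2\omega\,dx\,dt$. We have $v\in X_2$ and, by \eqref{chain2},
\begin{equation}\label{veq}
\pa_tv+\dv(bv)=\theta\dv(a\na v)+\theta\,a\na v\cdot\na v .
\end{equation}
Take a Whitney covering of $B(3/4)$ by cubes $\cC_j\Subset B(3/4)$ with bounded overlap, whose sides $r_j\le1$ are comparable to their distances to the boundary. A subordinate partition of unity gives $\omega=\sum_j\omega_j$, where
\[
0\le\omega_j\in C_0^\infty(\cC_j),\qquad|\na\omega_j|\le cr_j,\qquad|\na^2\omega_j|\le c,\qquad r_j^2\le c\,\omega\ \text{ on }\cC_j .
\]
Let $\varphi_k=\sum_{j\le k}\omega_j$, so that $|\na\varphi_k|\le c\sqrt\omega$. Test \eqref{veq} with $\varphi_k$. By Young's inequality and $\theta|J|\le1$,
\[
\int v\varphi_k\,dx\,\Big|_{t_1}^{t_2}\ge\nu\theta\int_J\!\int|\na v|^2\varphi_k\,dx\,dt-\frac\nu4W-c-\int_J|\pb{v\na\varphi_k}|\,dt .
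\]
So the lemma follows by letting $k\to\infty$, once we know that
\begin{equation}\label{flux}
\int_J|\pb{v\na\varphi_k}|\,dt\le\frac\nu4W+c\Lambda\qquad\text{for all }k.
\end{equation}

In the second part of Theorem \ref{T1}, the drift has the stream matrix $\tilde d(x,t)=\theta(d-[d]_{0,1})(x,\theta t)$, and $\int_{\Om_\theta}|\tilde d|^2\le c\theta\Gamma^2$. Since $\pb{v\na\varphi_k}=-\int\tilde d\na v\cdot\na\varphi_k\,dx$, estimate \eqref{flux} follows from Young's inequality, as in \cite{SSSZ,AD}.

We turn to the first part. Consider a box $P=\cC_j\times I$ with $I\subset J$. By \eqref{veq} and Lemma \ref{L.poinc}, inequality \eqref{self} holds for $v$ on $P$ with $h=h_1+h_2$, where
\[
h_1=cM|\na v|,\qquad h_2(z)=c\theta\int_P\frac{|\na v(z')|^2}{\pd{z-z'}^{n+1}}\,dz'.
\]
Since $(n+1)p_1<n+2$, Minkowski's inequality gives
\[
\Big(\fint_Ph_2^{p_1}\Big)^{1/p_1}\le c\theta r_j\fint_P|\na v|^2 .
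\]
By \eqref{absorb}, we have $Nv\le g_1+g_2$, where the functions $g_i=\cR h_i$ satisfy
\[
\int_Pg_1^2\,dz\le c\int_P|\na v|^2dz,\qquad\int_Pg_2\,dz\le c\theta r_j\int_P|\na v|^2dz .
\]
Let $f=(v-(v)_P)\na\omega_j$. Then $\pb f=\pb{v\na\omega_j}$ on $I$. By (H1) and (H4), $f$ has an H-gradient $g\le cr_j(g_1+g_2)$ which vanishes for $x$ outside the support of $\omega_j$. We apply Proposition \ref{P.dual}(b) with $\lambda=T$. For $s_1,s_2\ge0$ with $s_1+s_2>T$ we have $s_1+s_2\le4\theta s_1^2+2s_2$. Therefore
\begin{equation}\label{bad}
\int_I|\pb{f-f^T}|\,dt\le c\delta\int_P\big(\theta r_j^2g_1^2+r_jg_2\big)dz\le c\delta\theta\int_P|\na v|^2\omega\,dz .
\end{equation}

For each $j\le k$, cover $J$ up to finitely many points by intervals $I\subset J$ of length $r_j^2$ with overlap at most two. This is possible because $|J|\ge1$. Assign each time to one of these intervals. Let $F_j(\cdot,t)$ be the field $f^T(\cdot,t)$ constructed above for the interval to which $t$ is assigned. Then $F_j$ vanishes for $x\notin\cC_j$ and $|\na F_j|\le cT$. By the bounded overlap of the cubes, $F=\sum_{j\le k}F_j$ satisfies $|\na F|\le cT$. Summing \eqref{bad} and applying \eqref{top} to $F$, we obtain
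\[
\int_J|\pb{v\na\varphi_k}|\,dt\le c\delta W+\int_J|\pb F|\,dt\le c\delta W+cKT .
\]
The constants here do not depend on $\delta$, so we may require that $c\delta\le\nu/4$. This proves \eqref{flux}.
\end{proof}

Fix a time $t_0$ outside the null set of Lemma \ref{L.log}, with $|t_0+3T/8|<1$.

\begin{lemma}\label{L.meas}
For all $s>0$,
\begin{align*}
\big|\{z\in B(5/8)\times]-T,t_0-1[\ :\ v>V(t_0)+c_1\Lambda+s\}\big|&\le cT/s,\\
\big|\{z\in B(5/8)\times]t_0+1,0[\ :\ v<V(t_0)-c_1\Lambda-s\}\big|&\le cT/s .
\end{align*}
\end{lemma}

\begin{proof}
The argument is that of \cite{M1}. The superlevel sets of $\omega$ are convex, so the weighted Poincar\'e inequality \cite[Lemma 3]{M1} gives
\[
\int|v-V(t)|^2\omega\,dx\le c\int|\na v|^2\omega\,dx .
\]
Put $E(t)=\frac{\nu\theta}2\big|\int_{t_0}^t\int|\na v|^2\omega\big|$. By \eqref{log}, we have $|v(x,t)-V(t)|\ge s+E(t)$ a.e.\ on either set. Since $\omega\ge1/c$ on $B(5/8)$, the slice of either set at time $t$ has measure at most $cT|E'(t)|(s+E(t))^{-2}$. Integration in $t$ gives the result.
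\end{proof}

\subsection{Harnack inequality}

We use the lemma of Bombieri and Giusti in the following form; see \cite{BG,M2} and \cite[Lemma 2.2.6]{SC}. Let $(P_r)_{1/2\le r\le1}$ be an increasing family of sets of finite measure, let $U>0$, and let $A\ge1$. Suppose that
\[
\sup_{P_\rho}U^\sigma\le\frac{A}{(r-\rho)^{A}|P_1|}\int_{P_r}U^\sigma,\qquad
|\{z\in P_1:\ln U>s\}|\le\frac{A|P_1|}s
\]
for all $0<\sigma\le1$, $1/2\le\rho<r\le1$ and $s>0$. Then $\sup_{P_{1/2}}U$ is bounded by a constant depending only on $A$.

\begin{proof}[Proof of Theorem \ref{T1}]
By translation and scaling we may assume that $Q(z,R)=Q$. After adding a positive constant to $u$, which is sent to zero at the end, we may also assume that $\inf u>0$. We pass to the time variable fixed in \eqref{theta}.

Each point of $B(1/2)\times]-3T/4,-T/2[$ lies in $P^+_{1/2}$ for some box $P\Subset B(5/8)\times]-T,t_0-1[$ of side $1/(8\sqrt n)$. By Lemmas \ref{L.sup} and \ref{L.meas}, the function
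\[
U=\exp\big(\theta(v-V(t_0)-c_1\Lambda)\big)
\]
satisfies the above hypotheses on the family $P_r^+$, with $A=A(n,\nu)$. Hence
\[
v\le V(t_0)+c_1\Lambda+cT\qquad\text{in }B(1/2)\times]-3T/4,-T/2[ .
\]
Likewise, each point of $B(1/2)\times]-T/4,0[$ lies in $P^-_{1/2}$ for some box $P\Subset B(5/8)\times]t_0+1,0[$ of the same side. Taking $U=\exp(\theta(V(t_0)-c_1\Lambda-v))$, we get
\[
v\ge V(t_0)-c_1\Lambda-cT\qquad\text{in }B(1/2)\times]-T/4,0[ .
\]
In the original variables, this is the Harnack inequality with the constant $e^{c(\Lambda+T)}$. By \eqref{theta}, the sum $\Lambda+T$ is at most $c(1+K)^3$ in the first part and at most $c(1+K+\Gamma)^2$ in the second.
\end{proof}

\subsection{H\"older continuity and the Liouville theorem}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $u$ be a bounded weak solution in $Q(z,R)$, and let $H$ be the constant in \eqref{harnack} for this cylinder. Apply Theorem \ref{T1} to $u-\inf_{Q(z,R)}u$ and to $\sup_{Q(z,R)}u-u$, and add the two inequalities. This gives
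\begin{equation}\label{decay}
\osc_{Q(z,R/2)}u\le(1-1/H)\osc_{Q(z,R)}u .
\end{equation}
Since $1-1/H\le2^{-1/H}$ and weak solutions are locally bounded, (i) follows by iteration.

For (ii), choose $c_*$ so that $C(2c_*)^3\le1$. Then for large $R$ we may take $H=\ln R$ in the cylinder $Q(R)$. For large $j$ and all $l>j$, estimate \eqref{decay} yields
\[
\osc_{Q(2^j)}u\le2\sup|u|\prod_{k=j+1}^l\Big(1-\frac1{k\ln2}\Big).
\]
The product tends to zero as $l\to\infty$.
\end{proof}

{\it Remark.} Definition \ref{def} also includes the solutions obtained by approximation, for every $b\in\cM(Q)$. Let $u_k$ be uniformly bounded solutions with the mollified drifts $b_{\eps_k}$, $\eps_k\to0$. On interior cylinders these drifts satisfy \eqref{M} with the same $K$. By \eqref{cacc} with $\gamma(s)=s+{\rm const}$, and by \eqref{X2}, the functions $\na u_k$ and suitable H-gradients of $u_k$ are bounded in $L_{2,\rm loc}$. By \eqref{decay}, a subsequence converges locally uniformly to some $u\in X_2$. For a test function $\varphi$ supported in a small box $P$, Proposition \ref{P.dual}(b) gives
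\[
\int|\langle b_{\eps_k}-b,u_k\na\varphi\rangle|\,dt\le c\lambda\|D_{\eps_k}-D\|_{1,P}+O(1/\lambda),
\]
uniformly in $k$. Proposition \ref{P.dual}(c) gives $\pb{u_k\na\varphi}\to\pb{u\na\varphi}$. Hence $u$ is a weak solution.

\section{On the size of the Harnack constant and a counterexample}\label{S3}

In this section $a=\mathbb I$, and the only nonzero entries of the stream matrices are $d_{12}=-d_{21}$. Thus $b=(\pa_2d_{12},-\pa_1d_{12},0,\dots,0)$. We shall use the following observation several times. A union of intervals of length $l$, repeated with period $\tau\ge l$, fills at most the fraction
\begin{equation}\label{frac}
\min\{1,\ l/\tau+2l/r^2\}
\end{equation}
of any interval of length $r^2$.

The example for part (i) consists of unit discs of fluid which travel with speed $L^2$ and occupy a fraction of order $1/L$ of the plane. Each disc passes a given point so quickly that \eqref{osc} holds with $K$ of order $L$. The effective diffusivity, however, is at least of order $L^4/L$. Moving discs appear in the counterexamples of \cite{SVZ,AD}. The passage to the effective equation is the classical two-scale expansion; see \cite{BLP,FP}.

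\begin{proof}[Proof of Theorem \ref{T3}]
(i) Fix $\Psi\in C_0^\infty(]-2,2[^2)$ with $\Psi(y)=y_2$ on the unit disc. For $L\ge6$, regard $\Psi$ as a function on the torus $\mathbb T=(\R/L\mathbb Z)\times(\R/4\mathbb Z)$, and put
\[
d_{12}(x,t)=L^2\Psi(x_1-L^2t,x_2).
\]
For a fixed $x$, the matrix $d(\cdot,t)$ vanishes on $B(x,1)$ unless $t$ lies in a union of intervals of length $6L^{-2}$ with period $L^{-1}$. If $r\le1$, then \eqref{frac} and $|\na d|\le cL^2$ give
\[
\fint_{Q(z,r)}|d-[d]_{x,r}|\le cL^2r\min\Big\{1,\frac1L+\frac1{L^2r^2}\Big\}
\le c\Big(Lr+\min\Big\{L^2r,\frac1r\Big\}\Big)\le cL .
\]
If $r\ge1$, the left side is at most $2\fint_{Q(z,r)}|d|\le cL^2(L^{-1}+L^{-2})\le cL$. So \eqref{osc} holds with the constant $cL$ on all of $\R^{n+1}$. The same is true of $d^\eps(x,t)=d(x/\eps,t/\eps^2)$ for every $\eps>0$. Let $b^\eps$ be the corresponding drift.

On $\mathbb T$ put $v=L^2(\pa_2\Psi,-\pa_1\Psi)$ and
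\[
\cL=-\Delta+(v-L^2e_1)\cdot\na .
\]
Since $\dv v=0$, the kernels of $\cL$ and of its adjoint consist of the constants. So $\cL\phi=f$ has a smooth solution whenever $f$ is smooth and has mean zero. Let $\cL\phi_1=-v_1$. Multiplying this equation by $\phi_1$, we see that
\[
\mu:=1+\fint_{\mathbb T}|\na\phi_1|^2=1-\fint_{\mathbb T}v_1\phi_1 .
\]
Consequently we can also solve
\[
\cL\phi_2=1-\mu-v_1\phi_1+2\pa_1\phi_1 .
\]
On the unit disc we have $v=L^2e_1$, and hence $\Delta\phi_1=L^2$. Testing with a fixed bump function gives $\int_{\mathbb T}|\na\phi_1|^2\ge L^4/c$. Since $|\mathbb T|=4L$,
\begin{equation}\label{mu}
\mu\ge L^3/c .
\end{equation}

The function $u_0=e^{-\mu t}\cos x_1$ is positive on $\overline Q$ and satisfies $\pa_tu_0=\mu\pa_1^2u_0$. With $y=(x_1/\eps-L^2t/\eps^2,\,x_2/\eps)$, put
\[
U=u_0+\eps\phi_1(y)\,\pa_1u_0+\eps^2\phi_2(y)\,\pa_1^2u_0 .
\]
Direct computation gives
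\begin{align*}
(\pa_t+b^\eps\cdot\na-\Delta)U={}&\eps^{-1}(v_1+\cL\phi_1)\,\pa_1u_0\\
&+(\mu-1+v_1\phi_1-2\pa_1\phi_1+\cL\phi_2)\,\pa_1^2u_0+O(\eps)=O(\eps),
\end{align*}
uniformly in $Q$ for fixed $L$. Let $u^\eps$ be the classical solution with drift $b^\eps$ which equals $u_0$ on the parabolic boundary of $Q$. By the maximum principle, $u^\eps>0$ and $u^\eps-U=O(\eps)$. Therefore
\[
\liminf_{\eps\to0}\mathcal H(u^\eps)\ge\frac{u_0(0,-5/8)}{u_0(0,-1/8)}=e^{\mu/2}.
\]
In view of \eqref{mu}, it remains to choose $L$ as a small multiple of $K$, and then $\eps$ small.

(ii) Take $d_{12}=Lx_2$ with $L=K/2$, so that $b=Le_1$. The function $u=\exp(Lx_1/2-L^2t/4)$ is a solution, and $\mathcal H(u)\ge u(0,-5/8)/u(0,-1/8)=e^{L^2/8}$.

(iii) For $0<s\le1$ and $L\ge1$, let $\sigma_L(t)$ be equal to $L$ on intervals of length $L^{-2}$ repeated with period $L^{s-2}$, and to zero elsewhere. Take $d_{12}=\sigma_L(t)x_2$, so that $b=\sigma_L(t)e_1$. For $r\le1$, the bound \eqref{frac} gives
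\begin{equation}\label{spikes}
\fint_{Q(z,r)}|d-[d]_{x,r}|^s\le c\fint_{t-r^2}^t(r\sigma_L)^s\le c(Lr)^s\min\{1,L^{-s}+2(Lr)^{-2}\}\le c .
\end{equation}
The function $u=\exp(x_1+t-\int_0^t\sigma_L)$ is a positive Lipschitz solution. For large $L$,
\[
\ln\mathcal H(u)\ge-\frac12+\int_{-5/8}^{-1/8}\sigma_L\,dt\ge\frac14L^{1-s}-\frac12 ,
\]
which is unbounded when $s<1$.
\end{proof}

{\it Remark.} Take $s=1$ in the last construction, and put $\sigma=\sum_{k\ge1}k^{-2}\sigma_{2^k}$. By \eqref{spikes}, the drift $b=\sigma(t)b_0(x)$ satisfies \eqref{morrey} in $Q$, with a finite $K$, for every bounded divergence-free field $b_0$. The norm of $\sigma_L$ in $L_\ell(-1,0)$ is comparable to $L^{1-1/\ell}$, so $\sigma\notin L_\ell$ for any $\ell>1$. For drifts from $L_\infty(BMO^{-1})$, from $L_2(L_\infty)$, or from the Morrey spaces of \cite{NU}, the function $\pb f$ belongs to some $L_\ell$ with $\ell>1$ whenever $f=f(x)$ is a test field. Hence, unless $b_0$ vanishes in the unit ball, $b$ lies in $\cM(Q)$ but not in the sum of these spaces.

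\end{document}
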